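\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\begin{document}
\title{A classification of the Iwasawa modules of minimal dimension for $SL_n(\mathbb{Z}_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

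\begin{abstract}
For $n\geq 4$ we classify the modules that attain the Ardakov--Wadsley bound for a compact group with Lie algebra $\mf{sl}_n(\Qp)$, and more generally all Iwasawa modules of canonical dimension less than $2n-4$, both in characteristic zero and in characteristic $p$. Up to finite dimensional modules, they are induced from stabilisers of lines and hyperplanes. It follows that the infinite dimensional irreducible admissible mod $p$ or Banach space representations of $GL_n(\Qp)$ in this range come from degenerate principal series.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the case of equality in the canonical dimension estimate of Ardakov and Wadsley \cite[Theorem A]{AW}, which was extended to non-split groups by Ardakov and Johansson \cite{AJ}. Fix a prime $p$, and let $R$ be either a finite extension $K$ of $\Qp$ or a perfect field $k$ of characteristic $p$. For a compact $p$-adic analytic group $G$, the finitely generated modules over the Iwasawa algebra $RG$ are the duals of the admissible Banach space representations of $G$ when $R=K$ (\cite{ST}), and of the admissible smooth representations when $R=k$ (\cite[\S 1]{Ko}). We write $d(M)$ for the canonical dimension of such a module (\cite[\S 2.5]{AW}), also known as the Gelfand--Kirillov dimension of the representation. Let $\mc{M}_i(G)$ be the category of modules with $d(M)\leq i$, so that $\mc{M}_0(G)$ consists of the finite dimensional modules.

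Suppose that the Lie algebra $\mc{L}(G)$ is $\mf{sl}_n(\Qp)$. For $p\nmid 2n$ the estimate says that an infinite dimensional $KG$-module has $d(M)\geq n-1$, and it is observed in \cite[\S 1.2]{AW} that an induced module attains this bound. We will show that for $n\geq 4$ there is no other way to attain it. Let $\PP$ be the disjoint union of the space of lines and the space of hyperplanes in $\mathbb{Q}_p^n$. It is the space of parabolic subalgebras of codimension $n-1$ in $\mc{L}(G)$, so $G$ acts on it with finitely many orbits, all of them open. We write $G_z$ for the stabiliser of $z\in\PP$. Our main result holds for every $p$.

\begin{thm}
\label{thm: main}Let $n\geq 4$, let $G$ be a compact $p$-adic analytic group with Lie algebra $\mf{sl}_n(\Qp)$, and let $z_1,\dots,z_s$ represent the orbits of $G$ on $\PP$. Let $M$ be a finitely generated $RG$-module with $d(M)<2n-4$. Then there are finitely generated $RG_{z_i}$-modules $V_i$, unique up to isomorphism, and a homomorphism
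\[
M\longrightarrow\bigoplus_{i=1}^{s}RG\otimes_{RG_{z_i}}V_i
\]
with finite dimensional kernel and cokernel. We have $d(V_i)\leq 1$, and the $V_i$ are finite dimensional if $d(M)\leq n-1$. Moreover, for $0\leq j\leq n-4$, induction is an equivalence of categories
\[
\prod_{i=1}^{s}\mc{M}_j(G_{z_i})\xrightarrow{\ \sim\ }\mc{M}_{n-1+j}(G)/\mc{M}_0(G).
\]
\end{thm}

For example, if $G=SL_n(\Zp)$ and $R=\Fp$, then $\mc{M}_{n-1}(G)/\mc{M}_0(G)$ has exactly $2(p-1)p^{n-2}$ simple objects, two for each irreducible mod $p$ representation of $GL_{n-1}(\Fp)$. The range in the theorem is optimal. Indeed, the measures on the Grassmannian of planes form a module of dimension $2n-4$, and its characteristic variety shows that it is not of the stated form.

For representations of the non-compact group we obtain the following. We write $d(\pi)$ for the canonical dimension of the dual of $\pi$.

\begin{thm}
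\label{thm: main2}Let $n\geq 4$. Let $\pi$ be an irreducible admissible smooth $k$-representation, or a topologically irreducible admissible $K$-Banach space representation, of $GL_n(\Qp)$ with a central character. Assume that $0<d(\pi)<2n-4$. Then $\pi$ is the quotient of $\Ind_P^{GL_n(\Qp)}\sigma$ by a finite dimensional subrepresentation, where $P$ is the stabiliser of a line or a hyperplane and $\sigma$ is a finite dimensional irreducible representation of its Levi quotient.
\end{thm}

Supersingular representations are not subquotients of proper parabolic inductions (\cite{He}). Hence, for $n\geq4$, every irreducible admissible supersingular $\overline{\mathbb{F}}_p$-representation of $GL_n(\Qp)$ has Gelfand--Kirillov dimension at least $2n-4$.

The conclusion of Theorem \ref{thm: main2} fails for the representations of minimal dimension when $n=2$, because the supersingular representations of $GL_2(\Qp)$ have dimension one. We do not settle the case $n=3$, and our proof does not extend to $SL_n$ over a proper extension of $\Qp$.

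Earlier work has concentrated on the values that $d(M)$ can take. Besides \cite{AW} and \cite{AJ}, we mention that Timmins \cite{Ti} excludes dimension one in characteristic $p$ for split groups over proper extensions of $\Qp$. Sorgdrager \cite{So} and Zhao \cite{Zh} determine the dimension of Banach space representations of $GL_2$ with an infinitesimal character. The closest analogues of our theorems that we know of are archimedean: the classifications of Tamori \cite{Ta} for real groups of type $A$, and of Bai, Chen, Liu and Sun \cite{BCLS} for $GL_n(\mathbb{C})$. The case $n=3$ is exceptional in \cite{Ta} too, on account of Torasso's representation.

Theorem \ref{thm: main} has no counterpart for the enveloping algebra, which has an abundance of modules of dimension $n-1$ coming from holonomic $\mc{D}$-modules on projective space. We therefore work in characteristic $p$ and lift to characteristic zero at the end. The groups $G^{p^m}$ become commutative as $m\to\infty$, and in the limit we attach to each microlocalisation of $M$ a commutative Banach algebra. Each point of its spectrum gives a linear form on $\mc{L}(G)$ with values in the space $B^{\varphi=p}$ of Fargues and Fontaine. A version of Bernstein's inequality shows that the coadjoint orbit of this form has dimension at most $2d(M)$.

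In our range, the form is then a matrix of rank one modulo scalars. Unique factorisation on the Fargues--Fontaine curve forces its image or its kernel to be defined over $\Qp$, so the spectrum maps to the totally disconnected space $\PP$. The key point is that the resulting idempotents, being fixed by Frobenius, act \emph{exactly} on the microlocalised module, although the Banach algebra itself acts only asymptotically. A Hartogs argument, which needs $n\geq4$, turns them into a system of imprimitivity in the sense of Mackey.

The use of high $p$-th powers to obtain rigidity is familiar from \cite{AWZ} and \cite{Ch}. Regarding a representation as a sheaf on a $p$-adic flag variety, and constructing operators as limits along Frobenius, are ideas of Colmez \cite{Co}.

Section \ref{sec: spectra} constructs the spectra and the idempotents for an arbitrary Lie algebra. Section \ref{sec: main} specialises to $\mf{sl}_n$ and proves Theorem \ref{thm: main}, and Section \ref{sec: GLn} deduces Theorem \ref{thm: main2}.

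\section{Microlocal Spectra and Idempotents\label{sec: spectra}}

In this section $\mf{g}$ is any $\Qp$-Lie algebra of finite dimension $D$, and $L\subseteq\mf{g}$ is a lattice with $[L,L]\subseteq p^2L$. Let $G=\exp L$ be the corresponding uniform group, and write $gy$ for the adjoint action of $g\in G$ on $y\in L$. All filtrations are decreasing.

Filter $kG$ by the powers of its maximal ideal $\mf{m}$. Then $A:=\gr kG=\Sym(k\otimes_{\Zp}L)$, and $G$ acts trivially on $A$. Fix a finitely generated $kG$-module $M$ with a good filtration. The support $\Ch(M)\subseteq\Spec A$ of $\gr M$ has dimension $d(M)$, so that $\dim_kM/\mf{m}^jM=O(j^{d(M)})$. See \cite[\S 7.4]{DDMS} and \cite[\S 5]{AB} for these facts.

For a nonzero homogeneous $h\in A$, let $Q_h$ and $M_h$ be the microlocalisations of $kG$ and $M$ at the powers of $h$ (\cite[\S 2.4]{AW}). They are complete, with $\gr Q_h=A[1/h]$ and $\gr M_h=(\gr M)[1/h]$. There are natural filtered maps $Q_h\to Q_{hh'}$ and $M_h\to M_{hh'}$, and we have $Q_1=kG$ and $M_1=M$. For an operator $T$ on a filtered vector space $V$ we put
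\[
\deg_VT=\sup\{j\mid TF^iV\subseteq F^{i+j}V\mbox{ for all }i\}.
\]

\begin{lem}
\label{lem: degree}For $a\in Q_h$ we have $\deg_{M_{hh'}}a\geq\deg_{M_h}a$.
\end{lem}

\begin{proof}
The space $F^iM_{hh'}$ is topologically spanned by elements $s^{-1}u$, where the symbol of $s\in kG$ is a power of $hh'$ and $u\in F^{i+\deg s}M$. As $A$ is commutative, the expansion $as^{-1}=\sum_{j\geq0}s^{-j-1}\ad(s)^j(a)$ converges in $Q_{hh'}$. Now use that $\deg_{M_h}\ad(s)^j(a)\geq j\deg s+\deg_{M_h}a$.
\end{proof}

Let $S=k[L]$ be the ordinary group algebra of the additive group $L$, with basis $(e^y)_{y\in L}$. Filter it by the powers of its augmentation ideal, so that $\gr S=A$. For $f=\sum c_ye^y\in S$ and $m\geq0$ put
\[
f_m=\sum c_y^{p^m}\exp(p^my)\in kG.
\]
The map $f\mapsto f_m$ is additive, and
\begin{equation}
(f^p)_m=f_{m+1},\qquad(gf)_m=gf_mg^{-1},\qquad(ff')_m\equiv f_mf'_m\bmod\mf{m}^{p^{2m}}.\label{eq: rules}
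\end{equation}
The congruence holds because $\exp$ induces an isomorphism $p^mL/p^{2m}L\cong G^{p^m}/G^{p^{2m}}$. Since $(e^y-1)_m=(\exp y-1)^{p^m}$, it follows that if $f$ has symbol $h$, then $f_m$ has symbol $h^{p^m}$ for all large $m$.

From now on $h$ has positive degree. Let $S_h$ be the localisation of $S$ at the $G$-stable set of elements whose symbol is a power of $h$. Consider the ring of sequences $(a_m)_{m\gg0}$ in $Q_h$ for which $p^{-m}\deg a_m$ is bounded below, modulo the ideal of sequences with $p^{-m}\deg a_m\to\infty$. By the previous paragraph, $f\mapsto(f_m)$ extends to a homomorphism from $S_h$ to this ring. The image of $\phi=f/s$ is represented by $\phi_m:=s_m^{-1}f_m$. Define
\[
w(\phi)=\liminf_{m\to\infty}\,p^{-m}\deg_{M_h}\phi_m.
\]
Then $2^{-w}$ is a $G$-invariant, submultiplicative, non-archimedean seminorm on $S_h$. It does not depend on the good filtration of $M$, and $w(1)=0$ if $M_h\neq0$.

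Let $\mc{A}_h$ be the separated completion of $S_h$. If $s\in S$ has symbol $h$, then $w(s^{\pm1})\geq\pm\deg h$, so $\mc{A}_h$ is a commutative Banach algebra over $k((s))$. Let $X_h(M)$ be its Berkovich spectrum. This is a compact Hausdorff $G$-space, and by \cite[Theorem 1.2.1]{Be} it is empty if and only if $M_h=0$, that is, if and only if $h$ vanishes on $\Ch(M)$. By Lemma \ref{lem: degree}, the natural map $S_h\to S_{hh'}$ induces a continuous map $X_{hh'}(M)\to X_h(M)$.

Let $X$ be a compact $G$-space. A \emph{system of imprimitivity} based on $X$, on a topological $G$-module, is a family of continuous linear operators $\epsilon_E$ indexed by the clopen sets $E\subseteq X$. It is required to be additive on disjoint unions and to satisfy
\[
\epsilon_X=1,\qquad\epsilon_{E\cap E'}=\epsilon_E\epsilon_{E'},\qquad g\epsilon_Eg^{-1}=\epsilon_{gE}.
\]

\begin{prop}
\label{prop: idempotents}The module $M_h$ carries a system of imprimitivity based on $X_h(M)$. These systems are compatible with the maps $M_h\to M_{hh'}$ and $X_{hh'}(M)\to X_h(M)$.
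\end{prop}

\begin{proof}
By the Shilov idempotent theorem \cite[Theorem 7.4.1]{Be}, the characteristic function of a clopen set $E$ comes from a unique idempotent $1_E\in\mc{A}_h$. Choose $\phi=f/s\in S_h$ with $w(\phi-1_E)>0$. Since $\phi^p-1_E=(\phi-1_E)^p$, we have $w(\phi^p-\phi)>0$. But $(\phi^p)_m=\phi_{m+1}$ by (\ref{eq: rules}), so $\deg_{M_h}(\phi_{m+1}-\phi_m)\to\infty$. As $M_h$ is complete, the $\phi_m$ converge to an operator $\epsilon_E$ of degree greater than $-\infty$.

If $w(\psi)>0$, then $\psi_m\to0$ on $M_h$. Hence $\epsilon_E$ does not depend on $\phi$. If $\phi$ and $\phi'$ are close enough to $1_E$ and $1_{E'}$, we may use $\phi\phi'$ to compute $\epsilon_{E\cap E'}$ and $g\phi$ to compute $\epsilon_{gE}$. When $E$ and $E'$ are disjoint, we may use $\phi+\phi'$ to compute $\epsilon_{E\cup E'}$. This gives the required identities. Finally, by Lemma \ref{lem: degree}, the image of $\phi$ in $S_{hh'}$ may be used for the preimage of $E$ in $X_{hh'}(M)$.
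\end{proof}

To use Proposition \ref{prop: idempotents} we need to know what the points of $X_h(M)$ are. A point is represented by a $k$-algebra homomorphism $\xi\colon S_h\to C$ with $v\circ\xi\geq w$, where $(C,v)$ is a complete algebraically closed valued field. Put $\chi(y)=\xi(e^y)$. Then $v(\chi(y)-1)\geq1$, so $\chi\colon L\to1+\mf{m}_C$ is a continuous character. Fix $t\in C$ with $v(t)=1$, and define
\[
\bar{\xi}(y)=t^{-1}(\chi(y)-1)\bmod\mf{m}_C.
\]
This is a linear form on $L/pL$, and hence a geometric point of $\Spec A$. If $s$ has symbol $h$, then $v(\xi(s))=\deg h$. Therefore
\begin{equation}
h(\bar{\xi})\neq0.\label{eq: reduction}
\end{equation}

We recall some rings from \cite{FF}. For $r>0$, the ring $B^b=W(\OO_C)[1/p,1/[t]]$ has the valuation $v_r(\sum p^i[c_i])=\inf_i(v(c_i)+ir)$. Let $B_r$ be its completion for $v_r$, with unit ball $B_r^{\circ}$, and let $B$ be its completion for all the $v_r$ together. We need three facts.

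\begin{itemize}
\item[(B1)] $B$ is a domain, and a nonzero element of $B$ is invertible in $B_r$ whenever $r$ is not a slope of its Newton polygon. This excludes only a discrete set of $r$ (\cite[\S\S 1.4--1.6]{FF}).
\item[(B2)] The map $u\mapsto\log[u]$ is a $\Qp$-linear isomorphism $1+\mf{m}_C\to B^{\varphi=p}$ (\cite[\S 4.4]{FF}).
\item[(B3)] If $a_1a_2=b_1b_2\neq0$ with $a_i,b_i\in B^{\varphi=p}$, then $a_1\in\Qp b_1$ or $a_1\in\Qp b_2$ (\cite[Th\'eor\`eme 6.2.1]{FF}).
\end{itemize}

By (B2), $\Xi(y)=\log[\chi(y)]$ extends to a $\Qp$-linear map $\Xi\colon\mf{g}\to B^{\varphi=p}$, which is nonzero by (\ref{eq: reduction}). Let $\rho=\rho(\xi)$ be the rank of the alternating form $\Xi([y,x])$ over the fraction field of $B$. This is the dimension of the coadjoint orbit of $\Xi$. We bound it by counting, in two ways, the independent functions $g\mapsto\xi(gf)$ on $G$ at a given precision. Let $\bar{k}$ be the algebraic closure of $k$ in $C$, and extend $\xi$ to $\bar{S}=\bar{k}[L]$.

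\begin{lem}
\label{lem: upper}For all large $m$ there is an ideal $J\subseteq\bar{S}$ of codimension $O(p^{2md(M)})$ such that $v(\xi(gf))\geq p^{m-1}/2$ for all $f\in J$ and $g\in G$.
\end{lem}

\begin{proof}
Give $M$ the $\mf{m}$-adic filtration. By (\ref{eq: rules}), $f\mapsto f_m$ makes $V=M/\mf{m}^{p^{2m}}M$ into an $S$-module whose annihilator $\mf{a}$ is $G$-stable. Since $k$ is perfect, its dimension is $O(p^{2md(M)})$.

We claim that $w(f)\geq p^{m-1}$ for $f\in\mf{a}$. Let $y_1,\dots,y_D$ be a basis of $L$, and put $b_i=(e^{y_i}-1)_m$. Given $j\geq0$, let $\nu=\max(0,\lceil j/p^m\rceil-D)$. By looking at monomials in $A$, we see that $\mf{m}^j\subseteq\sum_{|\alpha|=\nu}b^{\alpha}kG$. Now $f_m$ commutes with each $b_i$ modulo $\mf{m}^{p^{2m}}$, and $f_mM\subseteq\mf{m}^{p^{2m}}M$. Hence
\[
f_m\mf{m}^jM\subseteq\mf{m}^{(\nu-1)p^m+p^{2m}}M.
\]
Thus $\deg_Mf_m\geq p^{2m}-(D+1)p^m\geq p^{2m-1}$ when $m$ is large. Since $f_{l+1}\equiv f_l^p$ modulo $\mf{m}^{p^{2l}}$, induction gives $\deg_Mf_l\geq p^{l+m-1}$ for all $l\geq m$. The claim follows from Lemma \ref{lem: degree}.

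Now choose $u\in\bar{V}=\bar{S}\otimes_SV$ with $\dim\bar{S}u$ maximal, and let $J$ be the annihilator of $u$. Its codimension is at most $\dim V$. Choose $f^{(1)},\dots,f^{(c)}\in\bar{S}$ such that the $f^{(i)}u$ form a basis of $\bar{S}u$. Suppose that $fu'\notin\bar{S}u$ for some $f\in J$ and $u'\in\bar{V}$. Then, for general $\lambda\in\bar{k}$, the vectors $f^{(i)}(u+\lambda u')$ and $f(u+\lambda u')=\lambda fu'$ are linearly independent, which contradicts the choice of $u$. So $J\bar{V}\subseteq\bar{S}u$, and therefore $J^2\subseteq\bar{k}\mf{a}$. As $\mf{a}$ is $G$-stable, the claim gives $2v(\xi(gf))\geq p^{m-1}$ for $f\in J$.
\end{proof}

For $y\in L$, let $u_y$ be the function $g\mapsto\chi(gy)$ on $G$. Note that $u_yu_{y'}=u_{y+y'}$.

\begin{lem}
\label{lem: lower}Suppose that $\rho>0$, and let $\delta>0$. There is an integer $b$ with the following property. For all large $l$ there are a subset $\Gamma\subseteq G$ with $p^{\rho(l-b)}$ elements and an integer $N=O(lp^{(1+\delta)l})$ such that the $\OO_C$-span $\mc{S}\subseteq\OO_C^{\Gamma}$ of the functions $u_y$ contains $t^N\OO_C^{\Gamma}$.
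\end{lem}

\begin{proof}
Choose $x_1,\dots,x_{\rho},y_1,\dots,y_{\rho}\in L$ such that the matrix $(\Xi([y_j,x_i]))$ has nonzero determinant. By (B1), we may fix $r$ such that this matrix is invertible over $B_r$. For $a\in\mathbb{Z}_p^{\rho}$ put $g(a)=\exp(\sum a_jy_j)$ and
\[
U_i(a)=[\chi(x_i)]^{-1}[u_{x_i}(g(a))]-1.
\]
For small $a$ we have $U_i(a)=\exp(\Xi(g(a)x_i-x_i))-1$ in the $\Qp$-Banach algebra $B_r$. So $U=(U_i)$ is a convergent power series in $a$, with no constant term and with invertible linear term. Let $\Psi=\sum_{\nu\geq1}\Psi_{\nu}$ be its compositional inverse, where $\Psi_\nu$ is homogeneous of degree $\nu$.

Since $\Psi$ is again convergent, there is an integer $c\geq1$ such that $\Psi_{\nu}$ has coefficients in $p^{-c\nu}B_r^{\circ}$ and such that, for all large $b$ and all $a\in p^b\mathbb{Z}_p^{\rho}$,
\[
U_i(a)\in p^{b-c}B_r^{\circ}\quad\mbox{and}\quad\Psi(U(a))=a.
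\]
Fix such a $b$ with $b-2c\geq c/\delta$. Let $a$ run through a set of representatives for $(p^b\Zp/p^l\Zp)^{\rho}$, and let $\Gamma$ be the set of the $g(a)$. We regard functions on $\Gamma$ as functions of $a$.

Put $q=\lceil\delta l\rceil$ and $l'=l+q$. The terms $\Psi_{\nu}(U(a))$ with $\nu>l/(b-2c)$ have entries in $p^lB_r^{\circ}$, and the other $\Psi_{\nu}$ have coefficients in $p^{-q}B_r^{\circ}$. So for each $j$ there is a finite sum $F_j=\sum_y\beta_y[u_y]$, with $\beta_y\in B_r^{\circ}$, such that
\[
v_r(F_j(a)-p^qa_j)\geq l'r\quad\mbox{for all }a.
\]
By density we may assume that $\beta_y\in B^b$. Write $\beta_y=\sum_ip^i[c_i]$, so that $v(c_i)\geq-ir$. Let $\beta'_y$ be the sum of the terms with $0\leq i<l'$, and put $F'_j=\sum_y\beta'_y[u_y]\in W(C^{\Gamma})$.

Consider the $W(\OO_C)$-module $\mc{N}=W(\mf{m}_C)[1/p]+p^{l'}W(C)$. It contains $\beta_y-\beta'_y$, and it contains every element of $B^b$ with $v_r\geq l'r$. Hence
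\[
F'_j(a)-p^qa_j\in\mc{N}\cap W(C)=W(\mf{m}_C)+p^{l'}W(C).
\]
So for $0\leq i<l'$, the $i$-th Witt coordinate $F'_{ij}$ of $F'_j$ takes values in $\OO_C$, and reduces modulo $\mf{m}_C$ to the $i$-th Witt coordinate $\lambda_{ij}(a)\in\Fp$ of $p^qa_j$. On the other hand, put $\tau=t^{\lceil l'r\rceil}$. Then $[\tau]\beta'_y\in W(\OO_C)$. Since $\mc{S}$ is an $\OO_C$-algebra, $[\tau]F'_j$ lies in $W(\mc{S})$, and so $F'_{ij}\in\tau^{-p^i}\mc{S}$.

The $\lambda_{ij}(a)$ determine $a$ modulo $p^l$. Therefore
\[
\prod_{i,j}\left(1-(F'_{ij}-\lambda_{ij}(a))^{p-1}\right)\in\tau^{-\rho p^{l'}}\mc{S}
\]
reduces modulo $\mf{m}_C$ to the characteristic function of $a$. These functions form a basis of $\OO_C^{\Gamma}$, so we may take $N=\rho p^{l'}\lceil l'r\rceil$.
\end{proof}

\begin{prop}
\label{prop: orbit}Every $\xi\in X_h(M)$ satisfies $\rho(\xi)\leq2d(M)$.
\end{prop}

\begin{proof}
We may assume that $\rho>0$. Take $\Gamma$ and $N$ as in Lemma \ref{lem: lower}, and apply Lemma \ref{lem: upper} with the least admissible $m$ such that $p^{m-1}/2\geq N+1$. We find that $\mc{S}\subseteq\mc{S}_0+t^{N+1}\OO_C^{\Gamma}$, where $\mc{S}_0$ is spanned by $O(N^{2d(M)})$ functions. As $\mc{S}$ contains $t^N\OO_C^{\Gamma}$, these functions span $C^{\Gamma}$ over $C$. Hence
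\[
p^{\rho(l-b)}=O\left((lp^{(1+\delta)l})^{2d(M)}\right).
\]
Let $l\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Small Modules for Iwasawa algebras\label{sec: main}}

We now take $n\geq4$, $\mf{g}=\mf{sl}_n(\Qp)$ and $L=p^c\mf{sl}_n(\Zp)$ with $c\geq2$. Until the proof of Theorem \ref{thm: main} we keep $G=\exp L$. We call a finitely generated module \emph{small} if its canonical dimension is less than $2n-4$.

If $z\in\PP$ is a line, let $\mf{s}_z\subseteq\mf{g}$ be the space of matrices that kill $z$. If $z$ is a hyperplane, let $\mf{s}_z\subseteq\mf{g}$ be the space of matrices with image in $z$. Let $W_z\subseteq\Spec A$ be the linear subspace cut out by $L\cap\mf{s}_z$. It has dimension $n$, it is defined over $\Fp$, and it depends only on the reduction $\bar{z}$ of $z$ modulo $p$. In particular there are only finitely many $W_z$.

The trace pairing identifies $\Spec A$ with the space of $n\times n$ matrices modulo scalars. Then $W_z$ consists of the classes of the matrices with image in the line $\bar{z}$, or which kill the hyperplane $\bar{z}$. Two matrices of rank at most one cannot differ by a nonzero scalar. So $W_z\cap W_{z'}=0$ if $\bar{z}\neq\bar{z}'$ are both lines or both hyperplanes, and $\dim(W_z\cap W_{z'})=1$ if one is a line and the other a hyperplane. The same argument over $\Qp$ shows that
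\begin{equation}
\mf{s}_z+\mf{s}_{z'}=\mf{g}\quad\mbox{if }z\neq z'\mbox{ are both lines or both hyperplanes.}\label{eq: span}
\end{equation}

\begin{lem}
\label{lem: rational}Let $M$ be a small $kG$-module.

1) For every $\xi\in X_h(M)$ there is a $z\in\PP$ such that $\chi$ is trivial on $L\cap\mf{s}_z$. For any such $z$ we have $\bar{\xi}\in W_z$.

2) $\Ch(M)\subseteq\bigcup_zW_z$, and either $M$ is finite dimensional or $n-1\leq d(M)\leq n$.
\end{lem}

\begin{proof}
1) View $\Xi$ as a nonzero matrix of trace zero with entries in $B^{\varphi=p}$, and work over an algebraic closure of the fraction field of $B$. We have $\rho=n^2-\sum\mu_i^2$, where $(\mu_i)$ is the partition of $n$ formed by the dimensions of the spaces $\ker(\Xi-\lambda)^j/\ker(\Xi-\lambda)^{j-1}$. Since $\Xi$ is not scalar, $\rho\geq2n-2$. If all $\mu_i$ were at most $n-2$, we would have $\rho\geq n^2-(n-2)^2-4=4n-8$, contrary to Proposition \ref{prop: orbit}. So $\Xi=\lambda+\alpha\beta$ for a nonzero column vector $\alpha$ and a nonzero row vector $\beta$.

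Suppose that neither $\alpha$ nor $\beta$ is a multiple of a vector over $\Qp$. The $g\in GL_n(\Qp)$ for which the first two entries of $g\alpha$ are linearly independent over $\Qp$ form a nonempty Zariski open set. So do the $g$ for which the third and fourth entries of $\beta g^{-1}$ are linearly independent over $\Qp$. After conjugating $\Xi$, we may assume that $g=1$ lies in both sets. The four entries $\Xi_{ij}=\alpha_i\beta_j$ with $i\in\{1,2\}$ and $j\in\{3,4\}$ are then nonzero elements of $B^{\varphi=p}$, and $\Xi_{13}\Xi_{24}=\Xi_{14}\Xi_{23}$. By (B3), one of $\beta_3/\beta_4$ and $\alpha_1/\alpha_2$ lies in $\Qp$. This is a contradiction.

Hence the line spanned by $\alpha$, or the kernel of $\beta$, is defined over $\Qp$. Call it $z$. Then $\Xi(y)=\beta y\alpha=0$ for $y\in\mf{s}_z$, and (B2) shows that $\chi$ is trivial on $L\cap\mf{s}_z$. The last assertion is clear from the definition of $\bar{\xi}$.

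2) If $h$ vanishes on every $W_z$, then $X_h(M)$ is empty by 1) and (\ref{eq: reduction}), so $h$ vanishes on $\Ch(M)$. This gives the inclusion, and hence $d(M)\leq n$. If $M$ is infinite dimensional, then some $X_h(M)$ has a point $\xi$, and $2d(M)\geq\rho(\xi)\geq2n-2$.
\end{proof}

Next we collect some facts about induced modules. If $R=K$, let $\OO$ be its ring of integers, with uniformiser $\varpi$ and residue field $k$. If $R=k$, let $\OO=W(k)$ and $\varpi=p$. By a \emph{torsion} module we mean a finitely generated $\OO G$-module killed by a power of $\varpi$. Its dimension is taken over $\OO G$, which agrees with the dimension over $kG$ when it is killed by $\varpi$. We will use the standard fact that a finitely generated lattice $M^{\circ}$ in a $KG$-module $M$ satisfies
\[
d_{KG}(M)=d_{kG}(M^{\circ}/\varpi)=d_{\OO G}(M^{\circ})-1.
\]

For a closed subgroup $H\subseteq G$ and a pseudocompact $\OO H$-module $V$, put $\Ind_H^GV=\OO G\widehat{\otimes}_{\OO H}V$. This functor is exact and faithful, and on finitely generated modules it raises the dimension by $\dim G/H$. We call a finitely generated $\OO G$-module \emph{induced} if it has the form $I=\bigoplus_i\Ind_{G_{z_i}}^GV_i$, where the $z_i$ represent the orbits of $G$ on $\PP$. A $KG$-module is induced if it has an induced lattice.

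An induced module has an evident system of imprimitivity based on $\PP$. Its \emph{fibres} $I_z=\bigcap_{E\ni z}\epsilon_EI$ satisfy $I_{z_i}=V_i$. The restriction of $I$ to an open subgroup is again induced, with the same system of imprimitivity. A nonzero induced module has dimension at least $n-1$.

Conversely, a finitely generated $kG$-module with a system of imprimitivity based on $\PP$ is induced. Indeed, its continuous dual $\pi$ is a smooth representation and a module over the ring of locally constant functions on $\PP$. Let $\pi_z$ denote its stalks. The natural map from $\pi$ to the sum of the smooth inductions of the $\pi_{z_i}$ is bijective on all stalks, and is therefore bijective. Now dualise. The duals of the $\pi_{z_i}$ are finitely generated by Nakayama's lemma, since induction preserves coinvariants.

\begin{lem}
\label{lem: ext}Let $I$ and $I'$ be small induced torsion modules, and let $F$ be an $\OO G$-module of finite length.

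1) $\Ext^j_{\OO G}(F,I')=0$ for $j\leq2$.

2) The map $\bigoplus_i\Ext^j_{\OO G_{z_i}}(I_{z_i},I'_{z_i})\to\Ext^j_{\OO G}(I,I')$ is bijective for $j\leq1$.

The same statements hold over $KG$, with $F$ finite dimensional. They also hold with $G$ replaced by any open subgroup.
\end{lem}

\begin{proof}
Let $H\subseteq H'$ be closed subgroups of $G$. Let $V$ be a finitely generated $\OO H'$-module, and let $V'$ be a pseudocompact $\OO H$-module. Since $H$ is torsion-free, $V'$ has a projective resolution of length $\dim H+1$ (\cite{Br}). So $\Ind_H^{H'}V'$ has a resolution of this length by products of copies of $\OO H'$. The functor $\Ext^j(V,-)$ vanishes on such products for $j<\dim H'+1-d(V)$. By dimension shifting,
\begin{equation}
\Ext^j_{\OO H'}(V,\Ind_H^{H'}V')=0\quad\mbox{for }j<\dim H'/H-d(V).\label{eq: vanishing}
\end{equation}
Taking $H'=G$ and $H=G_{z_i}$ gives 1), because $n-1\geq3$.

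For 2), fix $z=z_i$. By Shapiro's lemma, it is enough to show that $\Ext^j_{\OO G_z}(I_z,I'/I'_z)=0$ for $j\leq1$. The Pontryagin dual of $I'/I'_z$ is the space of compactly supported sections of a $G_z$-equivariant sheaf on $\PP\setminus\{z\}$. This set consists of three orbits of the parabolic subgroup fixing $z$, of dimensions $n-1$, $n-1$ and $n-2$. Each of them is locally closed and is a disjoint union of compact, relatively open $G_z$-orbits. Hence $I'/I'_z$ has a finite filtration whose quotients are products of modules $\Ind_H^{G_z}I'_{z'}$, where $H=G_z\cap G_{z'}$ has codimension at least $n-2$ in $G_z$. Since $d(I_z)\leq n-4$, the required vanishing follows from (\ref{eq: vanishing}).

Over $KG$, apply the same argument to lattices and invert $p$. Passing to a lattice raises $d(V)$ by one. But an $\OO$-flat $V'$ has a projective resolution of length $\dim H$, so the range of vanishing is unchanged. Finally, we have only used that $G$ is a torsion-free open pro-$p$ subgroup of $SL_n(\Qp)$.
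\end{proof}

By 2), every homomorphism between small induced modules commutes with the $\epsilon_E$, and these modules are closed under kernels, cokernels and extensions.

Let $M$ be a small torsion module or a small $KG$-module. A \emph{hull} of $M$ is a homomorphism $M\to M^{\sharp}$ to an induced module of the same kind whose kernel and cokernel have dimension at most $0$. By 1), for every small induced $I'$,
\begin{equation}
\Ext^j(M^{\sharp},I')\xrightarrow{\ \sim\ }\Ext^j(M,I')\quad\mbox{for }j\leq1.\label{eq: hull}
\end{equation}
In particular, hulls are unique and functorial when they exist.

\begin{prop}
\label{prop: pure}Every small pure $kG$-module $M$ has a hull.
\end{prop}

\begin{proof}
If $M$ is finite dimensional, take $M^{\sharp}=0$. Otherwise $d(M)\geq n-1\geq3$ by Lemma \ref{lem: rational}. Since $M$ is pure, it has a good filtration such that all associated primes of $\gr M$ have dimension $d(M)$ (\cite[Appendix IV]{Bj}). Briefly, if $j$ is the grade of $M$ and $M'=\Ext^j(M,kG)$, then $M$ embeds in $\Ext^j(M',kG)$, and the latter has a good filtration whose graded module embeds in $\Ext^j_A(\gr M',A)$.

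Let $Y$ be the union of the intersections of two distinct subspaces $W_z$. It has dimension one. Call a nonzero homogeneous $h\in A$ \emph{separating} if it vanishes on all but at most one of the $W_z$. Products of linear forms show that the common zero set of the separating elements is $Y$. Choose finitely many separating elements $h_i$ with common zero set $Y$, and put
\[
M^{\sharp}=\ker\Bigl(\prod_iM_{h_i}\longrightarrow\prod_{i,j}M_{h_ih_j}\Bigr),
\]
where the map is the difference of the two restriction maps. Give $M^{\sharp}$ the filtration induced from $\prod_iM_{h_i}$, which is separated and exhaustive. Then
\[
\gr M\subseteq\gr M^{\sharp}\subseteq H^0(\Spec A\setminus Y,\gr M).
\]
The set $Y$ meets the closure of each associated point of $\gr M$ in codimension at least two. So the module on the right is finitely generated over $A$, by \cite[Proposition 5.11.1]{EGA}. Since $kG$ is complete, $M^{\sharp}$ is finitely generated and its filtration is good. Moreover $M\to M^{\sharp}$ is injective, and $\Ch(M^{\sharp}/M)\subseteq Y$. By Lemma \ref{lem: rational}(2), $M^{\sharp}/M$ is finite dimensional.

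It remains to construct a system of imprimitivity on $M^{\sharp}$ based on $\PP$. Let $h$ be separating, and let $\xi\in X_h(M)$. If $z$ is as in Lemma \ref{lem: rational}(1), then $h$ does not vanish on $W_z$, by (\ref{eq: reduction}). This decides whether $z$ is a line or a hyperplane. Since $\Xi\neq0$, (\ref{eq: span}) shows that $z$ is unique. We obtain a $G$-equivariant map
\[
\zeta\colon X_h(M)\longrightarrow\PP.
\]
The function $(\xi,y)\mapsto2^{-v(\chi(y)-1)}$ is continuous on $X_h(M)\times L$, because $v(\chi(y)-\chi(y'))\geq p^m$ whenever $y-y'\in p^mL$. Also, $L\cap\mf{s}_z$ has a basis that varies continuously with $z$, locally on $\PP$. So the graph of $\zeta$ is closed, and $\zeta$ is continuous.

By Proposition \ref{prop: idempotents}, the operators $\epsilon_{\zeta^{-1}(E)}$ form a system of imprimitivity on $M_h$ based on $\PP$. The products $h_ih_j$ are also separating, and $\zeta$ is compatible with restriction. Hence these operators commute with the maps $M_{h_i}\to M_{h_ih_j}$, and they act on $M^{\sharp}$.
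\end{proof}

\begin{prop}
\label{prop: main}Every small $RG$-module has a hull.
\end{prop}

\begin{proof}
We first treat torsion modules. Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of small torsion modules, and suppose that $M_1$ and $M_2$ have hulls. Push the sequence out along $M_1\to M_1^{\sharp}$. By (\ref{eq: hull}), the result is pulled back from an extension of $M_2^{\sharp}$ by $M_1^{\sharp}$. This extension is induced, and by the snake lemma it is a hull of $M$. Every torsion module is an iterated extension of pure $kG$-modules. So by Proposition \ref{prop: pure}, every small torsion module has a hull.

The functor $M\mapsto M^{\sharp}$ is $\OO$-linear, so it takes $kG$-modules to $kG$-modules. This settles the case $R=k$. The functor is also exact, since it turns a short exact sequence into a complex whose homology is both induced and of finite length.

Now let $M$ be a small $KG$-module with a finitely generated lattice $M^{\circ}$, and put $I_j=(M^{\circ}/\varpi^j)^{\sharp}$. By exactness, $I_j$ is flat over $\OO/\varpi^j$ and $I_{j+1}/\varpi^j=I_j$. The same then holds for the fibres. So $V_i=\varprojlim_j(I_j)_{z_i}$ is a finitely generated $\OO$-flat $\OO G_{z_i}$-module, and $I=\bigoplus_i\Ind_{G_{z_i}}^GV_i$ satisfies $I/\varpi^j=I_j$.

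In the limit we obtain a map $M^{\circ}\to I$ of $\OO$-flat modules whose reduction modulo $\varpi$ has finite dimensional kernel and cokernel. It follows that its own kernel and cokernel are finite dimensional modulo $\varpi$. Being $\varpi$-adically complete, they are finitely generated over $\OO$. So $M\to I[1/p]$ is a hull.
\end{proof}

Since the hull is canonical, it inherits any further symmetry of $M$.

\begin{lem}
\label{lem: symmetry}Let $\widetilde{G}$ be either $GL_n(\Qp)$ or a $p$-adic analytic group containing $G$ as an open subgroup. Let $M$ be the dual of an admissible representation of $\widetilde{G}$, and suppose that $M$ is a small $RG$-module. Then the action of $\widetilde{G}$ extends to $M^{\sharp}$, and $g\epsilon_Eg^{-1}=\epsilon_{gE}$ for all $g\in\widetilde{G}$.
\end{lem}

\begin{proof}
Let $g\in\widetilde{G}$, and put $H=G\cap g^{-1}Gg$. The restriction of $M^{\sharp}$ to $H$ is induced, with idempotents $\epsilon_E$. The pullback of $M^{\sharp}$ along $H\to G$, $x\mapsto gxg^{-1}$, is also induced, with idempotents $\epsilon_{gE}$. The maps $M\to M^{\sharp}$ and $M\xrightarrow{g}M\to M^{\sharp}$ exhibit these two modules as hulls of $M$ over $H$. By Lemma \ref{lem: ext} for $H$, there is a unique compatible isomorphism between them, and it respects the idempotents. This defines the action of $g$. The group law follows from uniqueness over smaller open subgroups.
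\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Write $\widetilde{G}$ for the group in the theorem, and let the $z_i$ now represent its orbits. For large $c$ it contains $G$ as an open subgroup. By Proposition \ref{prop: main} and Lemma \ref{lem: symmetry}, the fibre $V_i=M^{\sharp}_{z_i}$ is an $R\widetilde{G}_{z_i}$-module. The natural map
\[
\bigoplus_iR\widetilde{G}\otimes_{R\widetilde{G}_{z_i}}V_i\longrightarrow M^{\sharp}
\]
is a map of induced $RG$-modules that is bijective on every fibre, so it is an isomorphism. We have $d(V_i)\leq d(M)-(n-1)$. Also $d(M)\leq n$ by Lemma \ref{lem: rational}(2), applied to the reduction of a lattice if $R=K$. This proves existence, the bounds on $d(V_i)$, and essential surjectivity.

Let $I$ and $I'$ be small induced $R\widetilde{G}$-modules. By Lemma \ref{lem: ext}(1), $I'$ has no nonzero finite dimensional submodule. By the same statement, a homomorphism to $I'$ from a submodule of finite codimension in $I$ extends uniquely to $I$ over each open subgroup of $G$. By uniqueness the extension is $\widetilde{G}$-equivariant. So the morphisms $I\to I'$ are unchanged by passing to the quotient category. By Lemma \ref{lem: ext}(2), they preserve the fibres and are induced from maps of fibres. Hence induction is fully faithful, which also gives the uniqueness of the $V_i$.
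\end{proof}

\section{Small representations of \texorpdfstring{$GL_n(\mathbb{Q}_p)$}{GLn(Qp)}\label{sec: GLn}}

We keep $G=\exp L$ as in Section \ref{sec: main}. Let $z\in\PP$, and let $P\subseteq GL_n(\Qp)$ be its stabiliser, with unipotent radical $U$. By a \emph{$P$-module} we mean a finitely generated $RG_z$-module together with an action of $P$ by continuous operators that extends the action of $G_z$. For instance, the fibres $M^{\sharp}_z$ in Lemma \ref{lem: symmetry} are $P$-modules when $\widetilde{G}=GL_n(\Qp)$.

\begin{lem}
\label{lem: levi}Let $V$ be a simple $P$-module with $d(V)\leq1$. Then $V$ is finite dimensional, and $U$ acts trivially on it.
\end{lem}

\begin{proof}
We may assume that $z$ is the first coordinate line, the case of a hyperplane being symmetric. Write $\mc{L}(G_z)=\mf{t}\oplus\mf{s}_z$, where $\mf{t}$ is the centre of the Levi subalgebra and $\mf{s}_z=\mf{sl}_{n-1}(\Qp)\ltimes\mc{L}(U)$. Choose a lattice $L'=(L'\cap\mf{t})\oplus(L'\cap\mf{s}_z)$ in $\mc{L}(G_z)$, contained in $L$, with $[L',L']\subseteq p^2L'$. We apply Section \ref{sec: spectra} to $L'$ and $\bar{V}$, where $\bar{V}=V$ if $R=k$, and $\bar{V}$ is the reduction of a lattice if $R=K$.

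A linear form on $\mc{L}(G_z)$ that is nonzero on $\mc{L}(U)$ has $\rho\geq n-1$. One that vanishes on $\mc{L}(U)$ but not on $\mf{sl}_{n-1}$ has $\rho\geq2n-4$. Both numbers exceed $2$. By Proposition \ref{prop: orbit}, $\Xi$ vanishes on $\mf{s}_z$ at every point of every $X_h(\bar{V})$. By (\ref{eq: reduction}), $L'\cap\mf{s}_z$ therefore acts nilpotently on $\gr\bar{V}$. Hence $V$ is finitely generated over the principal ideal domain $RT$, where $T=\exp(L'\cap\mf{t})\cong\Zp$.

The group $SL_{n-1}(\Qp)$ acts $RT$-linearly on $V$. So $V$ has a finite stable filtration whose quotients embed in finite dimensional representations of $SL_{n-1}(\Qp)$ over residue fields of $RT$ or over its fraction field. The elementary matrix $u=e_{23}(1)$ is conjugate in $SL_{n-1}(\Qp)$ to $u^j$ for every $j\geq1$. Its eigenvalues in such a representation are thus permuted by every power map, and so they equal $1$. Hence $u$ acts unipotently on $V$.

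The element $e_{12}(1)ue_{12}(-1)=ue_{13}(1)$ then also acts unipotently, and it commutes with $u$. So $e_{13}(1)$ acts unipotently. All nontrivial elements of $U$ are conjugate in $P$, so every element of $U$ acts unipotently.

If $R=k$, it follows that some $e_{13}(p^j)$ acts trivially, and hence so does $U$. If $R=K$, a finite set of topological generators of the abelian group $U\cap G$ has a common nonzero fixed vector. A unipotent operator in characteristic zero has the same fixed vectors as its positive powers, so this vector is fixed by $U$. Since $V$ is simple, $V^U=V$ in this case too.

Finally, choose a maximal ideal $\mf{a}$ of $RT$ with $\mf{a}V\neq V$. As $T$ is central in $P/U$, $\mf{a}V$ is a $P$-submodule, and so it is zero. Since $RT/\mf{a}$ is finite dimensional over $R$, so is $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main2}]
Let $M$ be the dual of $\pi$. Since the centre acts by scalars, $M$ is a small $RG$-module. It has no $GL_n(\Qp)$-stable submodules other than $0$ and $M$. By Proposition \ref{prop: main} and Lemma \ref{lem: symmetry}, it has a $GL_n(\Qp)$-equivariant hull $M\to M^{\sharp}$. This map is injective, because $M$ is simple and infinite dimensional.

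Let $I\subseteq M^{\sharp}$ be a nonzero $GL_n(\Qp)$-stable induced submodule. It is infinite dimensional, so it meets $M$, and hence it contains $M$. Then $M^{\sharp}/I$ is both induced and finite dimensional, so $I=M^{\sharp}$. It follows that $M^{\sharp}$ is supported on just one of the two $GL_n(\Qp)$-orbits in $\PP$.

Let $z$ lie in this orbit, and put $V=M^{\sharp}_z$. A $P$-submodule $V'\subseteq V$ gives a stable induced submodule with fibre $gV'$ at $gz$. So $V$ is a simple $P$-module, and $d(V)\leq1$ by Theorem \ref{thm: main}. By Lemma \ref{lem: levi}, $\sigma=V^{*}$ is a finite dimensional irreducible representation of $P/U$.

Send a continuous linear form $\lambda$ on $M^{\sharp}$ to the function $g\mapsto(g\lambda)|_V$. This is a $GL_n(\Qp)$-equivariant map to the smooth, respectively continuous, parabolic induction $\Ind_P^{GL_n(\Qp)}\sigma$. It is bijective, since $M^{\sharp}$ is induced as an $RG$-module. The dual of $M\to M^{\sharp}$ is therefore a surjection $\Ind_P^{GL_n(\Qp)}\sigma\to\pi$ with finite dimensional kernel.
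\end{proof}

\end{document}
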